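\documentclass{amsart}

\usepackage{amsmath,amssymb,enumerate}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Symp}{Sp}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathbb{H}}

\begin{document}

\title{Babai's conjecture for large subsets of finite simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a generating set of size at least $|G|^{\delta}$ in a finite simple non-abelian group $G$ has a Cayley graph of diameter at most $(\log|G|)^{C}$. Here $\delta>0$ is arbitrary, and $C$ depends on $\delta$ but not on the rank of $G$. This reduces Babai's conjecture to the growth of sets of size at most $|G|^{\delta}$.
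\end{abstract}
\maketitle

\section{Introduction}

Two conjectures have guided the work on growth in a finite simple non-abelian group $G$. That of Liebeck, Nikolov, and Shalev \cite{LNS} asks for $G$ to be a product of $O(\log|G|/\log|A|)$ conjugates of any subset $A$ with $|A|\geq2$. The older conjecture of Babai \cite{BS} allows no conjugation. It asks that $\diam(G,A)\leq(\log|G|)^{O(1)}$ for every generating set $A$, where $\diam(G,A)$ is the diameter of the undirected Cayley graph.

The first conjecture was solved by separating the sets smaller than $|G|^{\delta}$ from the larger ones. For small sets, Dona, Mar\'oti, and Pyber \cite{DMP} obtained $|AB|\geq|A||B|^{1-\epsilon}$ when $B$ is normal. Gill, Lifshitz, Pyber, and Szab\'o \cite[Theorem 1.3]{GLPS} showed that $G$ is a product of $O_{\delta}(1)$ conjugates of any set of size at least $|G|^{\delta}$, and Lifshitz \cite{Lifshitz} finished the proof by making arbitrary sets grow to that size.

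Babai's conjecture is known for groups of Lie type of bounded rank, by work of Helfgott \cite{Helfgott}, Breuillard, Green, and Tao \cite{BGT}, and Pyber and Szab\'o \cite{PS}. In unbounded rank one has the bound $\exp(O((\log n)^{4}\log\log n))$ of Helfgott and Seress \cite{HS} for $\Alt(n)$, and the bound $q^{O(n(\log n)^{2})}$ of Halasi, Mar\'oti, Pyber, and Qiao \cite{HMPQ} for classical groups; see \cite{EMST} for a recent account. Polylogarithmic bounds hold when $A$ contains a permutation of small support \cite{BBS,BGHHSS} or a transvection \cite{GHS,Eberhard}. The results which assume only that $A$ is large need it to be very large. Keevash and Lifshitz \cite{KL} treat dense subsets of $\Alt(n)$. The polynomial Bogolyubov lemma of Evra, Kindler, and Lifshitz \cite{EKL}, combined with \cite{Eberhard}, treats subsets of $G=\SL_{n}(q)$ of size at least $|G|^{1-c}$ for some small $c>0$.

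We settle the whole range of large sets, in all finite simple groups.

\begin{theorem}\label{main}
For every $\delta>0$ there is a constant $C$ with the following property. If $G$ is a finite simple non-abelian group and $A$ is a generating set with $|A|\geq|G|^{\delta}$, then $\diam(G,A)\leq(\log|G|)^{C}$.
\end{theorem}

Theorem~\ref{main} is the counterpart of \cite[Theorem 1.3]{GLPS} without conjugation. Some power of $\log|G|$ is unavoidable: for odd $n$, the subgroup $\Alt((n+1)/2)$ and the cycle $(1\,2\,\ldots\,n)$ generate $\Alt(n)$ with diameter at least $n/4-1$. Applying the theorem to a ball gives a statement on arbitrary generating sets.

\begin{corollary}
Let $\delta$ and $C$ be as above, and let $A$ generate a finite simple non-abelian group $G$. If the ball of radius $R$ in the Cayley graph has at least $|G|^{\delta}$ elements, then $\diam(G,A)\leq R(\log|G|)^{C}$.
\end{corollary}

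Babai's conjecture is therefore equivalent to the assertion that, for some fixed $\delta>0$, balls of polylogarithmic radius have size at least $|G|^{\delta}$. We do not prove that assertion, and our exponent $C$ tends to infinity as $\delta$ tends to $0$.

As in \cite{BBS,EJ}, the plan is to find a short word of small support, to shrink its support, and to reach a whole conjugacy class. The first step adapts an idea of \cite{HS}: if a ball has stopped growing, then elements with many fixed points have large centralizers in it. For classical groups this rests on Proposition~\ref{rare}, which says that elements with a large fixed space are rare in such a ball. The second step is modelled on Jordan's argument for multiple transitivity. In the third step we use traces of products, as in \cite{GHS,Eberhard}, and a theorem of Guralnick and Saxl \cite{GS}. The proof depends on the classification of finite simple groups.

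\section{Finding elements of small support in alternating groups}

We begin with notation valid for any finite group $G=\langle A\rangle$. The word length of $g$ with respect to $A\cup A^{-1}$ is $|g|$, and $B(R)=\{g\in G:|g|\leq R\}$.

\begin{lemma}\label{stall}
For all positive integers $R_{0},k$ and every $\kappa>0$ there is an integer $R$ with $R_{0}\leq R\leq k^{1/\kappa}R_{0}$ and $|B(kR)|\leq|G|^{\kappa}|B(R)|$.
\end{lemma}

\begin{proof}
If the inequality failed at $R=k^{i}R_{0}$ for all integers $0\leq i\leq1/\kappa$, then some ball would have more than $|G|$ elements.
\end{proof}

For a point $y$ of a $G$-set and $X\subseteq G$, let $X_{y}$ be the set of elements of $X$ fixing $y$. If $D$ is a ball, then the orbit-stabilizer argument gives
\begin{equation}\label{os}
|D|\leq|Dy|\,|(D^{2})_{y}|,\qquad|D^{i}y|\,|(D^{j})_{y}|\leq|D^{i+j}|.
\end{equation}
We write $\Ent$ for Shannon entropy. In this section it is taken to the base $n$.

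\begin{proposition}\label{alt}
Let $0<\delta<1$, let $n$ be large in terms of $\delta$, and let $A$ generate $\Alt(n)$ with $|A|\geq n^{\delta n}$. Then some non-trivial element of length $n^{O_{\delta}(1)}$ moves at most $n/2$ points.
\end{proposition}

\begin{proof}
Choose an integer $r$ with $(3/4)^{r}\leq\delta/4$ and put $c=\delta/(20r)$. By Lemma~\ref{stall} there is a ball $D\supseteq A$ of radius at most $(3n)^{1/c}$ with $|D^{3n}|\leq n^{cn}|D|$. Let $g$ be uniform in $D$, and put $f(X)=\Ent(g|_{X})$ for $X\subseteq\Omega=\{1,\ldots,n\}$. Then $f(\Omega)=\log_{n}|D|\geq\delta n$, and adding a point to $X$ raises $f(X)$ by at most $1$.

Start from a set $X$ with $2cn\leq f(\Omega)-f(X)\leq3cn$, and add points to it for as long as some point raises $f$ by less than $c$. The resulting set $Y$ satisfies $0<f(\Omega)-f(Y)\leq3cn$, so $Y\neq\Omega$. Let $y$ be a tuple listing $Y$ and let $Q=(D^{2})_{y}$. For each $x\notin Y$ we have $\Ent(gx\mid gy)\geq c$, so at least $n^{c}$ elements of $D$ agree on $Y$ and differ pairwise at $x$. Thus $Q\neq\{1\}$, and $\langle Q\rangle$ has at most $n^{1-c}$ orbits outside $Y$. If $|Y|\geq n/2$, then any non-trivial element of $Q$ will do. Suppose that $|Y|<n/2$.

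Choose $u_{1},\ldots,u_{n}\in Q$ generating a group with the same orbits as $\langle Q\rangle$. If a set is not $Q$-invariant, then a random product $u_{1}^{e_{1}}\cdots u_{n}^{e_{n}}$ with $e_{i}\in\{0,1\}$ fails to preserve it with probability at least $1/2$. So, if a subgroup of $\langle Q\rangle$ has $n^{1-c}+m$ orbits outside $Y$, then adjoining a suitable such product lowers this number by at least $m/4$. In this way we find $h_{1},\ldots,h_{r}\in(D^{2n})_{y}$ generating a group with at most $\delta n/4+n^{1-c}$ orbits outside $Y$. Let $z$ be a tuple of representatives for these orbits.

For $a\in D$, the elements $ah_{i}a^{-1}$ belong to the pointwise stabilizer of the set $aY$ in $D^{2n+2}$. By (\ref{os}), the size of this stabilizer is at most
$$|(D^{2n+4})_{y}|\leq|D^{3n}|/|Dy|\leq n^{cn}|D|/n^{f(Y)}\leq n^{4cn}.$$
There are at most $2^{n}$ possible sets $aY$. Hence $(ah_{1}a^{-1},\ldots,ah_{r}a^{-1},az)$ takes at most $2^{n}n^{4crn+\delta n/4+n^{1-c}}<|D|$ values, and two distinct elements $a,b\in D$ give the same value. Then $a^{-1}b$ commutes with every $h_{i}$ and fixes $z$, so it fixes every point outside $Y$.
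\end{proof}

\section{Lower bounds on orbit sizes in irreducible groups}

In this section and the next, $V$ is a space of dimension $n$ over a field $F$ with $q$ elements, and
\begin{equation}\label{hyp}
G=\langle A\rangle\leq\GL(V)\text{ is absolutely irreducible},\qquad|A|\geq q^{\delta n^{2}}.
\end{equation}
From now on entropy is taken to the base $q$. A quantity is \emph{bounded} if it is bounded in terms of $\delta$ and the other parameters fixed in the statement at hand, and $n$ is always assumed large in terms of these. Put $\Lambda=n^{2}\log_{2}q$ and $R_{*}=\lceil\Lambda^{8}\rceil$. An element is \emph{short} if its length is at most a bounded power of $\Lambda$.

We often use the following remark. If $G$ acts on a vector space or a group in which chains of subspaces or subgroups have length at most $\ell$, then the $G$-translates of a subset generate no more than its $B(\ell)$-translates do.

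Our aim here is to show that short elements imitate random elements of $G$. A real function $f$ on the subspaces of a vector space is \emph{submodular} if $f(X+Y)+f(X\cap Y)\leq f(X)+f(Y)$. The next lemma is in the spirit of the work of Kazhdan and Polishchuk \cite{KP} on almost invariant subspaces.

\begin{lemma}\label{submodular}
Let a group $\langle S\rangle$ act linearly on a finite vector space of dimension $d$, and let $\theta>0$. Let $f$ be submodular, with $f(sX)\leq f(X)+\theta$ for all $s\in S$ and all $X$. Then some invariant subspace $X_{0}$ satisfies $f(X)\geq f(X_{0})-\theta d^{2}$ for all $X$.
\end{lemma}

\begin{proof}
Let $X_{0}$ minimize $f'(X)=f(X)-\theta(\dim X)^{2}$. This gives the inequality. If $sX_{0}\neq X_{0}$, then $X_{0}+sX_{0}$ and $X_{0}\cap sX_{0}$ have dimensions $\dim X_{0}\pm i$ with $i\geq1$. So $f'(X_{0}+sX_{0})+f'(X_{0}\cap sX_{0})\leq2f'(X_{0})+\theta-2\theta i^{2}$, contrary to minimality.
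\end{proof}

If $\mathcal{L}$ is a space of linear forms on $\End(V)$, then $g|_{\mathcal{L}}$ denotes the list of their values at $g$.

\begin{proposition}\label{random}
Assume (\ref{hyp}). There is a random element $g$ of $B(R_{*})$, distributed like its inverse, with the following properties.
\begin{enumerate}[\rm(a)]
\item $\Ent(g|_{\mathcal{L}})\geq(\delta/2)\dim\mathcal{L}$ for every $\mathcal{L}\leq\End(V)^{*}$.
\item $\E\dim(X\cap gY)\leq(\dim X\dim Y+1)/n$ for all $X,Y\leq V$.
\item Let $\mathfrak{p}\leq\End(V)$ and $0<c<1$. Suppose that $\dim(\mathfrak{a}\cap\mathfrak{p})\leq(1-c)\dim\mathfrak{a}+1$ for every subspace $\mathfrak{a}\leq\End(V)$ invariant under conjugation by $G$. Then $\E\dim(\mathfrak{a}\cap g\mathfrak{p}g^{-1})\leq(1-c)\dim\mathfrak{a}+2$ for every subspace $\mathfrak{a}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\beta=\Lambda^{-6}$, and first choose $g\in G$ with probability proportional to $e^{-\beta|g|}$. No probability exceeds $e^{\beta}/|A|$, so $\Ent(g)\geq\delta n^{2}-2\beta$. Multiplying $g$ on either side by an element of $A$ changes all probabilities by factors between $e^{-\beta}$ and $e^{\beta}$. It therefore changes the entropy of any function of $g$, and the mean of any function with values in $[0,\Lambda]$, by at most $\theta=4\beta\Lambda$.

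Apply Lemma~\ref{submodular} to the submodular functions
\begin{align*}
\mathcal{L}&\mapsto\Ent(g|_{\mathcal{L}})-\Ent(g)\dim\mathcal{L}/n^{2},\\
X&\mapsto\dim X\dim Y/n-\E\dim(X\cap gY),\\
\mathfrak{a}&\mapsto(1-c)\dim\mathfrak{a}+1-\E\dim(\mathfrak{a}\cap g\mathfrak{p}g^{-1}).
\end{align*}
The actions are those of $G\times G$ on $\End(V)^{*}$, of $G$ on $V$, and of $G$ on $\End(V)$ by conjugation. The first two are irreducible, so all three functions are non-negative on invariant subspaces. They are consequently at least $-\theta n^{4}\geq-4\Lambda^{-3}$ everywhere.

The event $|g|>R_{*}$ has probability at most $|G|e^{-\Lambda^{2}}\leq e^{-\Lambda}$. Conditioning on its complement changes the entropies and means above by $O(\Lambda e^{-\Lambda})$, and yields the required element.
\end{proof}

\section{Bounding the number of elements with a large fixed space}

This section contains the main estimate of the paper. We write $C_{V}(h)$ for the fixed space of $h$.

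\begin{proposition}\label{rare}
For all $\delta,\epsilon\in(0,1)$ there are $\eta>0$ and $C$ such that the following holds under (\ref{hyp}). For every integer $R_{0}\geq R_{*}$ there is an integer $R$ with $R_{0}\leq R\leq CR_{0}$ for which
$$|\{h\in B(3R):\dim C_{V}(h)\geq2\epsilon n\}|\leq q^{-\eta n^{2}}|B(R)|.$$
\end{proposition}

\begin{proof}
Put $\epsilon_{1}=\epsilon\delta/100$, and choose an integer $l\geq12/\delta$ with $(1-\epsilon)^{l}\leq\epsilon_{1}/4$. Let $L$ be an integer, large in terms of $l$ and $\epsilon_{1}$. Lemma~\ref{stall} provides $D=B(R)$, with $R/R_{0}$ bounded, such that $|D^{10}|\leq K|D|$ where $K=q^{n^{2}/L^{L+1}}$.

For a tuple $y$ of vectors put $p(y)=|(D^{3})_{y}|/|D^{3}|$. By (\ref{os}),
\begin{equation}\label{p}
K^{-1}\leq p(y)|Dy|\leq K,\qquad|D^{2}y|\leq K|Dy|.
\end{equation}
Define $M_{j}$ and $\phi(j)$ by
$$M_{j}=\sum_{y\in V^{j}}p(y)=\E_{h\in D^{3}}\,q^{j\dim C_{V}(h)}=q^{\phi(j)jn}.$$
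By H\"older's inequality $\phi$ is non-decreasing, and it takes values in $[0,1]$. So one of the integers $j=L^{i}\lceil n/L^{L}\rceil$ with $0\leq i<L$ satisfies $\phi(Lj)\leq\phi(j)+1/L$. Fix it and put $M=M_{j}$. Note that $j\leq n$ and $K\leq q^{jn/L}$.

It is enough to prove that $\phi(j)<\epsilon$. Indeed, the set in the statement then has at most $|D^{3}|Mq^{-2\epsilon jn}\leq q^{-\epsilon jn/2}|D|$ elements, and we may take $\eta=\epsilon/(2L^{L})$. Suppose then that $\phi(j)\geq\epsilon$. We write $X\lesssim Y$ for $X\leq q^{O_{l}(jn/L)}Y$. Thus $K\lesssim1$, $M_{Lj}^{1/L}\lesssim M$ and $M_{lj}\lesssim M^{l}$.

\smallskip
\emph{Step 1.} We show that the probability measure $\nu=p/M$ on $V^{j}$ satisfies, pointwise,
\begin{equation}\label{idempotent}
\nu*\nu\lesssim\nu,\qquad g\nu\lesssim\nu\quad(g\in D),
\end{equation}
where $*$ is additive convolution. The second inequality follows from (\ref{p}). Since $|D(y,y')|\leq|Dy||Dy'|$, (\ref{p}) also gives $p(y)p(y')\lesssim p(y,y')=p(y+y',y')$. For $z\in V^{j}$ we have $p(z)\geq K^{-1}q^{-jn}$, and H\"older's inequality gives
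$$\sum_{y'\in V^{j}}p(z,y')=\E_{h\in D^{3}}\big[1_{hz=z}\,q^{j\dim C_{V}(h)}\big]\leq p(z)^{1-1/L}M_{Lj}^{1/L}\lesssim p(z)M.$$
Together these prove the first inequality.

\smallskip
\emph{Step 2.} We construct a probability measure $\nu'$ on $V^{j}$ with
\begin{equation}\label{spread}
\nu'\lesssim\nu,\qquad\nu'\leq q^{-(1-\epsilon_{1})jn}.
\end{equation}
One can sample from $\nu$ by choosing $h\in D^{3}$ with probability $q^{j\dim C_{V}(h)}/(M|D^{3}|)$, and then $y$ uniformly in $C_{V}(h)^{j}$. For this $h$, the inequality $\Ent(h)\leq\log_{q}|D^{3}|$ says that $\E\dim C_{V}(h)\geq\phi(j)n\geq\epsilon n$.

Take $l$ independent such pairs $(h_{i},y_{i})$, and independently $l$ copies $g_{i}$ of the random element in Proposition~\ref{random}. Applying part (b) of that proposition $l$ times, we see that the expected codimension of $X=\sum_{i}g_{i}C_{V}(h_{i})$ is at most $(1-\epsilon)^{l}n+l/n\leq\epsilon_{1}n/2$. So $\dim X\geq(1-\epsilon_{1})n$ with probability at least $1/2$. Let $\nu'$ be the law of $\sum_{i}g_{i}y_{i}$ conditioned on this event. The first part of (\ref{spread}) comes from (\ref{idempotent}). The second holds because, given the $g_{i}$ and the $h_{i}$, the sum is uniform in $X^{j}$.

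\smallskip
\emph{Step 3.} Now let $y_{1},\ldots,y_{l}$ be independent with law $\nu'$, and let $z$ be their sum. By (\ref{idempotent}) and (\ref{spread}),
\begin{equation}\label{two}
\E\frac{p(y_{1},\ldots,y_{l})}{p(y_{1})\cdots p(y_{l})}\lesssim\frac{M_{lj}}{M^{l}}\lesssim1,\qquad\E\frac{1}{p(z)}\lesssim\sum_{w\in V^{j}}\frac{\nu(w)}{p(w)}=\frac{q^{jn}}{M}.
\end{equation}
For given $y_{i}$, let $\rho$ be the sum of the squares of the point probabilities of $\sum_{i}a_{i}y_{i}$, where the $a_{i}$ are independent and uniform in $D^{4}$. If $\psi$ is a non-trivial additive character of $F$, then Parseval's identity gives
$$\rho=q^{-jn}\sum_{\xi\in(V^{*})^{j}}\prod_{i=1}^{l}\big|\E_{a\in D^{4}}\psi(\xi(ay_{i}))\big|^{2}.$$
Suppose that the entries of $\xi$ span a space of dimension $t$. Proposition~\ref{random}(a) shows that $|D\xi|\geq q^{\delta tn/2}$. Using (\ref{spread}), orthogonality of characters and (\ref{os}), we get
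$$\E_{y_{i}}\big|\E_{a}\psi(\xi(ay_{i}))\big|^{2}\leq q^{\epsilon_{1}jn}\,\mathbb{P}_{a,a'\in D^{4}}(\xi a=\xi a')\leq q^{\epsilon_{1}jn}\frac{|(D^{8})_{\xi}|}{|D|}\leq q^{2\epsilon_{1}jn-\delta tn/2}.$$
For $t>t_{0}=8\epsilon_{1}j/\delta$ this is at most $q^{-\delta tn/4}$, whose $l$-th power is at most $q^{-3tn}$. The number of $\xi$ of rank at most $t$ is at most $q^{2tn}$. Therefore
\begin{equation}\label{three}
\E\rho\leq q^{-jn}(q^{2t_{0}n}+1).
\end{equation}

Fix $y_{1},\ldots,y_{l}$ for which the three random variables in (\ref{two}) and (\ref{three}) are each at most four times their mean. For $a\in D$, the probability that $a_{i}y_{i}=ay_{i}$ is at least $|(D^{3})_{y_{i}}|/|D^{4}|\gtrsim p(y_{i})$. Hence $(a_{1}y_{1},\ldots,a_{l}y_{l})$ lies in $D(y_{1},\ldots,y_{l})$ with probability
$$\gtrsim\frac{p(y_{1})\cdots p(y_{l})}{p(y_{1},\ldots,y_{l})}\gtrsim1.$$
When it does, $\sum_{i}a_{i}y_{i}\in Dz$. The Cauchy--Schwarz inequality now gives
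$$\rho\gtrsim1/|Dz|\gtrsim p(z)\gtrsim Mq^{-jn}.$$
Comparing this with (\ref{three}), we find $\phi(j)\leq16\epsilon_{1}/\delta+O_{l}(1/L)<\epsilon$, a contradiction.
\end{proof}

We record a consequence.

\begin{corollary}\label{cyclic}
Fix $\delta,\gamma\in(0,1)$. Let $\langle A\rangle\leq\GL(V)$ be irreducible, with $|A|\geq q^{\delta n^{2}}$. Then there is a short element $h$ such that the $F[h]$-module $V$ is generated by at most $\gamma n$ vectors.
\end{corollary}

\begin{proof}
The commutant of $A$ is a field $F_{1}$, of degree $b$ over $F$ say. As $|A|\leq q^{n^{2}/b}$, we have $b\leq1/\delta$. Let $F_{2}$ be the extension of $F_{1}$ of degree $e=\lceil1/\gamma\rceil!$. The set $A'=F_{2}^{\times}(A\cup\{1\})$, acting on the $(n/b)$-dimensional space $V\otimes_{F_{1}}F_{2}$, satisfies (\ref{hyp}) with $\delta/e$ in place of $\delta$. Its balls are the sets $F_{2}^{\times}B(R)$.

By Proposition~\ref{rare}, in one such ball of short elements the proportion having a fixed space of dimension at least $\gamma n/b$ is less than $1/|F_{2}|$. So some short $h$ has no eigenspace of this dimension with eigenvalue in $F_{2}$. An eigenvalue with so large an eigenspace has at most $1/\gamma$ conjugates over $F_{1}$, and would lie in $F_{2}$. Hence $h$ has no such eigenspace over the algebraic closure either. By the rational canonical form, $V$ is generated by at most $\gamma n/b$ vectors over $F_{1}[h]$, and so by at most $\gamma n$ vectors over $F[h]$.
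\end{proof}

\section{Finding elements of bounded support in classical groups}

In this section and the next we keep (\ref{hyp}), and $G$ is one of $\SL(V)$, $\SU(V)$, $\Symp(V)$, $\Omega(V)$. We still write $q=|F|$ in the unitary case. The \emph{support} of $x\in G$ will mean $\rk(x-1)$.

If $G\neq\SL(V)$, then we use the non-degenerate sesquilinear form to identify $V^{*}$ with $V$. We call $Y\leq V$ and $Y'\leq V^{*}$ \emph{independent} if either $G=\SL(V)$ or $Y\cap Y'=0$.

\begin{lemma}\label{witt}
Let $N\in\End(V)$ be non-scalar, and let $Y\leq V$ and $Y'\leq V^{*}$ be independent, of dimension at most $n/10$. Then every bilinear map $Y'\times Y\to F$ has the form $(\xi,v)\mapsto\xi(Tv)$ with $T$ in the additive group generated by the $G$-conjugates of $N$.
\end{lemma}

\begin{proof}
The group $G$ is generated by long root elements $t$, and these have support at most $2$. Replacing $N$ by a suitable $tNt^{-1}-N$, we may assume that $1\leq\rk N\leq4$. Write $V=V_{0}\oplus V_{0}'$ with $\dim V_{0}\leq16$, $NV\leq V_{0}$ and $NV_{0}'=0$, the sum being orthogonal if there is a form. Given $\lambda\in F$, choose $u\in V_{0}$ and $\zeta\in V_{0}^{*}$ with $\zeta(Nu)=\lambda$.

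Let $(v_{i})$ and $(\xi_{k})$ be bases of $Y$ and $Y'$. There is $g\in G$ such that the $V_{0}$-component of $gv_{i}$ is $u$ for $i=1$ and $0$ otherwise, while the restriction of $\xi_{k}g^{-1}$ to $V_{0}$ is $\zeta$ for $k=1$ and $0$ otherwise. To see this, note that $V_{0}'$ is large enough for the remaining components to be chosen linearly independent and so that all pairings, and all values of the forms, are preserved. Witt's theorem, or its evident analogue for $\GL(V)$, then applies, and there is room to correct the determinant and the spinor norm or Dickson invariant.

Now $\xi_{k}(g^{-1}Ngv_{i})$ is $\lambda$ for $i=k=1$ and $0$ otherwise. Reordering the bases and adding finishes the proof.
\end{proof}

\begin{lemma}\label{giant}
Fix $0<\alpha\leq\delta/20$. There are $\epsilon=\epsilon(\alpha,\delta)>0$ and a set $Q$ of short elements such that $\dim C_{V}(Q)\geq\epsilon n$, and such that $\langle Q\rangle$ has a composition factor $U$ on $V$, of dimension at least $(1-2\alpha)n$, on which $Q$ induces at least $q^{\delta n^{2}/2}$ maps.
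\end{lemma}

\begin{proof}
Let $X\leq V$ with $\alpha n\leq\dim X\leq(1-\alpha)n$, and let $\mathfrak{p}$ be the algebra of endomorphisms preserving $X$. Choose independent subspaces of $X$ and of its annihilator, each of dimension $\lceil\alpha n/3\rceil$, and put $c=\alpha^{2}/9$. By Lemma~\ref{witt}, $\mathfrak{a}\cap\mathfrak{p}$ has codimension at least $cn^{2}$ in any conjugation invariant $\mathfrak{a}\leq\End(V)$ containing a non-scalar. So Proposition~\ref{random}(c) applies. Iterating it, we find $g_{1},\ldots,g_{l}\in B(R_{*})$, with $l=l(\alpha,\delta)$, such that at most $q^{\delta n^{2}/2}$ endomorphisms preserve all the $g_{i}X$.

Put $\epsilon=\delta/(10l)$. By Lemma~\ref{stall} there is a ball $D\supseteq B(R_{*})$ of short elements with $|D^{4}|\leq q^{\epsilon n^{2}}|D|$. Let $w$ be a tuple of $\lceil\epsilon n\rceil$ linearly independent vectors, and put $Q=(D^{2})_{w}$. Then $|Q|\geq q^{-2\epsilon n^{2}}|D|$ by (\ref{os}).

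Suppose that $Q$ preserves a subspace $X$ as above. Then the set $D^{2}X$ of subspaces has at most $|D^{4}|/|Q|\leq q^{3\epsilon n^{2}}$ members. Considering the images of $(g_{1}X,\ldots,g_{l}X)$ under $D$ gives $|D|\leq q^{3l\epsilon n^{2}+\delta n^{2}/2}<|A|$, which is absurd. Hence one composition factor $U$ has dimension at least $(1-2\alpha)n$. At most $q^{4\alpha n^{2}}$ elements of $Q$ induce any given map on $U$, and $\delta-2\epsilon-4\alpha\geq\delta/2$.
\end{proof}

\begin{proposition}\label{small}
For fixed $0<\alpha\leq\delta/20$, some short element $x\neq1$ has support at most $2\alpha n$.
\end{proposition}

\begin{proof}
Take $\epsilon$, $Q$ and $U$ from Lemma~\ref{giant}, and take $\eta<1$ from Proposition~\ref{rare} with parameters $\delta$ and $\epsilon/2$. Apply Corollary~\ref{cyclic} to the action of $Q$ on $U$, with $\gamma=\eta/2$, and lift the generating vectors to $V$. This gives a short $h\in\langle Q\rangle$ and a tuple $z$ of at most $\eta n/2$ vectors which generates an $F[h]$-submodule of $V$ of codimension at most $2\alpha n$.

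Let $R$ be given by Proposition~\ref{rare} for $R_{0}=\max\{R_{*},|h|\}$. For $a\in B(R)$, the element $aha^{-1}$ lies in $B(3R)$ and fixes a space of dimension at least $\epsilon n$. So the pair $(aha^{-1},az)$ takes at most $q^{-\eta n^{2}/2}|B(R)|$ values, and two distinct $a,b\in B(R)$ give the same pair. The element $x=a^{-1}b$ commutes with $h$ and fixes $z$. It therefore fixes pointwise the submodule generated by $z$.
\end{proof}

Next we shrink the support.

\begin{proposition}\label{bounded}
Some short element different from $1$ has support at most $32/\delta$.
\end{proposition}

\begin{proof}
Put $\theta=\delta/8$, and take $x$ from Proposition~\ref{small} with $\alpha=\theta^{2}/16$. We let $G$ act on $V\oplus V^{*}$, and consider only subspaces of the form $X_{1}\oplus X_{2}$ with $X_{1}\leq V$ and $X_{2}\leq V^{*}$. Let $W_{0}=(x-1)(V\oplus V^{*})$, so that $\dim W_{0}\leq\theta^{2}n/4$.

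With $g$ as in Proposition~\ref{random}, put $f(X)=\Ent(g|_{X})$. Part (a), applied to $g$ and to $g^{-1}$, gives $f(X)\geq2\theta n\dim X$. Let $W$ minimize $f(X)-\theta n\dim X$ among the subspaces $X\geq W_{0}$. Then $\theta n\dim W\leq f(W_{0})\leq n\dim W_{0}$, whence $\dim W\leq\theta n/4$. Moreover
\begin{equation}\label{closed}
f(X)-f(W)\geq\theta n\dim(X/W)\qquad\text{for all }X\geq W.
\end{equation}

For $a\in G$ put $j(a)=\dim((W+aW_{0})/W)$. By irreducibility, $j(a)\geq1$ for some $a\in B(n)$. Given any $a$ with $j=j(a)\geq1$, we construct a new element $a'$.

Choose $u_{1},\ldots,u_{j}\in aW_{0}$, each lying in $V$ or in $V^{*}$, which are linearly independent modulo $W$. By (\ref{closed}), some $q^{\theta nj}$ or more elements of $B(R_{*})$ agree on $W$ and differ pairwise on $(u_{1},\ldots,u_{j})$. Put $i=\lfloor\theta j/2\rfloor$. At least $q^{\theta nj/2}$ of these elements agree also on $u_{1},\ldots,u_{i}$; let $b$ be one of them. At most $q^{j\dim W}<q^{\theta nj/2}$ of them map all of $u_{1},\ldots,u_{j}$ into $baW$; let $b'$ be one which does not.

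Put $a'=a^{-1}b^{-1}b'a$. Then $a'W_{0}\not\leq W$. Also $a'$ fixes pointwise the space $a^{-1}((aW_{0}\cap W)+\langle u_{1},\ldots,u_{i}\rangle)$, which has codimension $j-i$ in $W_{0}$. Thus
$$1\leq j(a')\leq j-\lfloor\theta j/2\rfloor,\qquad|a'|\leq2|a|+2R_{*}.$$

As long as $j\geq4/\theta$ we have $j(a')\leq(1-\theta/4)j$. After $O(\theta^{-1}\log n)$ steps we reach $j<4/\theta$, and then we make one more step. The resulting element $a$ has length at most $n^{O(1/\theta)}R_{*}$. It does not preserve $W_{0}$, so it does not commute with $x$. On the other hand $\dim(a-1)W_{0}<4/\theta$, and so
$$axa^{-1}-x=(a-1)(x-1)a^{-1}+(x-1)(a^{-1}-1)$$
has rank less than $4/\theta$. The element $axa^{-1}x^{-1}$ is as required.
\end{proof}

\section{Finding a classical subgroup of bounded dimension}

The goal of this section is a classical subgroup consisting of short elements. We need two results from the literature. The first is contained in \cite[Theorem 7.1]{GS}.

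\begin{proposition}\label{GS}
Let $L$ be a finite irreducible, primitive and tensor indecomposable linear group of degree $m>10$ over an algebraically closed field. Suppose that $L$ contains a non-scalar element of support less than $\sqrt{m}/2$. Then $L$ has a normal subgroup which is either a quasisimple classical group acting on its natural module, or an alternating group acting on its deleted permutation module.
\end{proposition}

The second is the main theorem of \cite{EMPS}.

\begin{proposition}\label{EMPS}
Let $S\subseteq\GL_{d}(F)$ be symmetric, with $|S^{3}|\leq K|S|$ and $K\geq2$. Then there are subgroups $H\trianglelefteq\Gamma\trianglelefteq\langle S\rangle$ such that $S$ is covered by $K^{O_{d}(1)}$ cosets of $\Gamma$, the group $\Gamma/H$ is nilpotent, and $H\subseteq S^{O_{d}(1)}$.
\end{proposition}

Fix a short element $x\neq1$ of bounded support $s$, as given by Proposition~\ref{bounded}. A \emph{short conjugate} is a conjugate of $x$ by a short element. For a conjugate $y$ put $W_{y}=(y-1)V$, and factor $y-1=\iota_{y}\kappa_{y}$, where $\iota_{y}:W_{y}\to V$ is the inclusion. The additive group $\mathfrak{s}$ generated by all the $y-1$ is generated by those with $y$ a short conjugate. In the presence of a form we have $C_{V}(y)^{\perp}=W_{y}$. So Lemma~\ref{witt} gives
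\begin{equation}\label{corner}
\kappa_{y}\,\mathfrak{s}\,\iota_{y'}=\Hom(W_{y'},W_{y})\qquad\text{whenever }W_{y}\cap W_{y'}=0.
\end{equation}
By Proposition~\ref{random}(b), any subspace of bounded dimension meets $W_{y}$ trivially for some short conjugate $y$.

\begin{lemma}\label{merge}
Let $x_{1},\ldots,x_{k}$ be short conjugates, with $k$ bounded. There is a group $L$, generated by these and boundedly many other short conjugates, with invariant subspaces $V_{1}<V_{2}$ of bounded dimension such that $U=V_{2}/V_{1}$ is absolutely irreducible and, for all $i$,
$$W_{x_{i}}=(x_{i}-1)V_{2},\qquad W_{x_{i}}\cap V_{1}=0.$$
In particular each $x_{i}$ is trivial on $V_{1}$ and on $V/V_{2}$. If there is a form, then $V_{1}=V_{2}\cap V_{2}^{\perp}$.
\end{lemma}

\begin{proof}
We abbreviate the subscript $x_{i}$ to $i$. Choose a short conjugate $x_{0}$ with $W_{0}\cap W_{i}=0$ for $1\leq i\leq k$. By (\ref{corner}), we can adjoin at most $2ks^{2}$ short conjugates to $x_{0},\ldots,x_{k}$ so that the $F$-span $\mathcal{A}$ of the resulting group $L$ satisfies $\kappa_{i}\mathcal{A}\iota_{0}=\Hom(W_{0},W_{i})$ and $\kappa_{0}\mathcal{A}\iota_{i}=\Hom(W_{i},W_{0})$. Since $\iota_{0}\kappa_{0}\in\mathcal{A}$, we get $\kappa_{i}\mathcal{A}\iota_{j}=\Hom(W_{j},W_{i})$ for $1\leq i,j\leq k$. That is, $(x_{i}-1)\mathcal{A}w=W_{i}$ whenever $0\neq w\in W_{j}$.

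Put $V_{2}=\mathcal{A}W_{1}\leq[V,L]$ and $V_{1}=\{v\in V_{2}:\kappa_{1}\mathcal{A}v=0\}$. The displayed assertions follow, as does the one on the form. If $v\in V_{2}\setminus V_{1}$, then $\mathcal{A}v$ contains a non-zero vector of $W_{1}$, so $\mathcal{A}v=V_{2}$. The same is true after extending scalars.
\end{proof}

\begin{lemma}\label{type}
The elements $x_{1},\ldots,x_{k}$ can be chosen so that $\dim U>100$ and the image of $L$ in $\GL(U)$ has a normal subgroup $C$ which is a quasisimple classical group with natural module the $F$-space $U$. The group $C$ is of the same type (linear, unitary, symplectic or orthogonal) as $G$, except that for even $q$ the last two types may be interchanged.
\end{lemma}

\begin{proof}
We assemble the $x_{i}$ from three lists.

\smallskip
\emph{The first list.} Put $m_{0}=100s^{2}$, $b=6s^{2}$ and $e=\lceil8s^{2}/\delta\rceil$. Call an $l\times l$ matrix $P$ over $F$ \emph{degenerate} if one of the following holds.
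\begin{enumerate}[(i)]
\item $\rk P\leq m_{0}$.
\item $P=P'P''$ over $\overline{F}$, where each row of $P'$ and each column of $P''$ has at most $b$ non-zero entries.
\item $P_{ij}=\alpha_{i}^{T}P^{ij}\beta_{j}$, where $\alpha_{i},\beta_{j}\in F^{s}$ and the $P^{ij}$ are $s\times s$ matrices over one subfield $F_{0}$ with $[F:F_{0}]>e$.
\end{enumerate}
There are at most $q^{2m_{0}l}$ matrices of the first kind, and at most $q^{1+2ls+\delta l^{2}/8}$ of the third. In (ii) we may assume that $P'$ has $lb$ columns, and then there are at most $(lb)^{2lb}$ choices for the positions allowed to be non-zero. For each choice, $P$ lies in the image of a quadratic map from affine space of dimension $2lb$. The closure of this image has dimension at most $2lb$ and degree at most $2^{2lb}$, so it has at most $(2q)^{2lb}$ points over $F$. We can therefore fix a bounded $l$ such that fewer than $q^{\delta l^{2}/2}$ matrices are degenerate.

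Fix $0\neq v\in W_{x}$ and $0\neq\xi\in V^{*}(x-1)$. Choose $h_{1},\ldots,h_{l}\in B(n)$ so that the forms $\xi_{i}=\xi h_{i}^{-1}$ are linearly independent. By Proposition~\ref{random}(a), the column $(\xi_{i}(gv))_{i}$ takes at least $q^{\delta l/2}$ values as $g$ runs over $B(R_{*})$. So there are short $g_{1},\ldots,g_{l}$ for which $P=(\xi_{i}(g_{j}v))$ is not degenerate. The first list consists of the elements $h_{i}xh_{i}^{-1}$ and $g_{j}xg_{j}^{-1}$.

\smallskip
\emph{The second list.} Take a short conjugate $x'$ with $W_{x}\cap W_{x'}=0$. By (\ref{corner}), the biadditive function $\tr((x-1)T(x'-1)T')$ of $T,T'\in\mathfrak{s}$ takes every value in $F$. For each proper subfield $F_{0}$ with $[F:F_{0}]\leq e$, there are thus short conjugates $y,y'$ with
$$\tr((x-1)(y-1)(x'-1)(y'-1))\notin F_{0}.$$
The second list consists of $x$, $x'$ and these elements $y,y'$.

\smallskip
\emph{The third list.} This is empty unless $G=\SL(V)$. In that case it contains, for each automorphism $\sigma$ of $F$ with $\sigma^{2}=1$, short conjugates $y_{1},y_{2},y_{3}$ violating the identity
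\begin{equation}\label{adjoint}
\tr((y_{1}-1)(y_{2}-1)(y_{3}-1))=\tr((y_{3}^{-1}-1)(y_{2}^{-1}-1)(y_{1}^{-1}-1))^{\sigma}.
\end{equation}
To see that these exist, let $\mathfrak{t}$ be the additive group generated by the pairs $(y-1,y^{-1}-1)$ with $y\in x^{G}$. Short conjugates suffice to generate it, and both sides of (\ref{adjoint}) extend to triadditive functions on $\mathfrak{t}$. Choose a basis in which $x_{31}\neq0$. With $E_{ij}$ the matrix units, let $\Delta_{ij}T=(1+E_{ij})T(1-E_{ij})-T$. One computes $\Delta_{12}\Delta_{23}\Delta_{13}T=-T_{31}E_{13}$. Hence there are $\lambda\neq0$ and $\mu$ such that $\mathfrak{t}$ contains $(\lambda E_{13},\mu E_{13})$, and so $(\lambda E_{ij},\mu E_{ij})$ for all $i\neq j$. But $\tr(E_{12}E_{23}E_{31})=1$, while $E_{31}E_{23}E_{12}=0$.

\smallskip
Apply Lemma~\ref{merge} to the union of the lists, and let bars denote the action on $U$. Each $g_{j}v$ gives a vector of $(\bar{y}-1)U$, and each $\xi_{i}$ gives a form in $U^{*}(\bar{y}-1)$, where $y$ is the corresponding member of the first list. The matrix of their pairings is $P$. As (i) fails, $m=\dim U>m_{0}$.

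We check the hypotheses of Proposition~\ref{GS} for $\bar{L}$ over $\overline{F}$. Its generators have support at most $s$. If it preserved a tensor decomposition, then a generator acting non-scalarly on the smaller factor would have support at least $\sqrt{m}>s$. If it were imprimitive, then some generator would move a block, so the blocks would have dimension at most $s$. Each generator would act non-trivially on at most $2s$ blocks, and a basis adapted to the blocks would show that $P$ satisfies (ii).

So Proposition~\ref{GS} applies. In the alternating case each generator acts as a scalar multiple of a permutation. Since its support is at most $s$, the scalar is $1$ and the permutation moves at most $2s+4\leq b$ points. Coordinates in the permutation module then give (ii) again.

Hence $\bar{L}$ has a normal classical subgroup $C$ whose natural module is defined over a subfield $F_{0}$ of $F$. Each $\bar{x}_{i}$ is a scalar multiple of a matrix over $F_{0}$, and this matrix is a similarity if $C$ has a form. As $\bar{x}_{i}$ fixes a space of dimension greater than $m/2$, it is itself a matrix over $F_{0}$, and an isometry if $C$ has a form. Since (iii) fails, $[F:F_{0}]\leq e$. A product of elements $x_{i}-1$ has the same trace on $U$ as on $V$, so the second list forces $F_{0}=F$.

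Isometries of a non-degenerate $\sigma$-sesquilinear form satisfy (\ref{adjoint}). So if $G=\SL(V)$, then $C=\SL(U)$ by the third list. Otherwise $C$ preserves the non-degenerate sesquilinear form induced on $U$, and this determines its type as stated.
\end{proof}

If $G$ is symplectic and $q$ is even, let $\tilde{V}$ be its orthogonal module of dimension $n+1$, and regard $G$ as an orthogonal group on it. In all other cases let $\tilde{V}=V$. We call $H\leq G$ \emph{natural} if $\tilde{V}=W\oplus C_{\tilde{V}}(H)$ with $\dim W>100$, and $H$ acts on $W$ as $\SL(W)$, $\SU(W)$, $\Symp(W)$ or $\Omega(W)$, according to the type of $G$. In the last three cases $W$ is to be non-degenerate.

\begin{proposition}\label{natural}
Some natural subgroup of $G$ consists of short elements.
\end{proposition}

\begin{proof}
Take $L$, $V_{1}$, $V_{2}$, $U$ and $C$ as above. The normal closure of $x_{1}$ in $L$ is trivial on $V_{1}$ and on $V/V_{2}$. Its kernel on $U$ is therefore nilpotent of class at most $2$, and its image is an extension of $C$ by an abelian group. So its third derived subgroup $N$ is perfect and induces $C$ on $U$. Being obtained by a bounded number of normal closures, $N$ is generated by short elements. Also $N$ embeds in $\GL_{d}(F)$ with $d$ bounded, because $L$ is generated by boundedly many elements of bounded support.

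We claim that all elements of $N$ are short. This is clear if $q$ is bounded, so let $q$ be large. Let $N_{1}$ be the soluble radical of $N$. The group $N/N_{1}$ is simple, of bounded rank and of order at least $q$. By \cite{BGT,PS} its diameter is at most a bounded power of $\log q$. So there is a symmetric generating set $S$ of $N$, consisting of short elements, which maps onto $N/N_{1}$. For any fixed $\kappa>0$, Lemma~\ref{stall} allows us to assume that $|S^{3}|\leq q^{\kappa}|S|$. If $\kappa$ is small in terms of $d$, then the subgroup $\Gamma$ in Proposition~\ref{EMPS} is not contained in $N_{1}$. As $N$ is perfect, both subgroups in that proposition are then equal to $N$. This proves the claim.

Put $C_{0}=C$, unless $q$ is even and $C=\Symp(U)$, in which case let $C_{0}=\Omega^{+}(U)\leq C$. Then $H^{1}(C_{0},U)=H^{1}(C_{0},U^{*})=0$, see \cite{JP}. Let $J$ be the group of all elements of $\GL(V)$ which are trivial on $V_{1}$ and on $V/V_{2}$ and induce an element of $C_{0}$ on $U$. A splitting of the filtration of $V$ gives $J=J_{1}\rtimes C_{0}$, where $J_{1}$ is the kernel on $U$. The subgroup $Z=1+\Hom(V/V_{2},V_{1})$ is central in $J$, and $J_{1}/Z$ is a direct sum of copies of $U$ and $U^{*}$. So $J_{1}/Z$ is completely reducible over the prime field, and its quotient modules have trivial first cohomology.

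Let $N_{0}=N\cap J$ and $J_{2}=(N_{0}\cap J_{1})Z$. Then $J_{2}$ is normal in $J$, and $N_{0}Z/J_{2}$ is a complement to $J_{1}/J_{2}$ in $J/J_{2}$. All complements are conjugate, so $N_{0}Z$ contains a $J$-conjugate $H$ of $C_{0}$. Since $H$ is perfect, $H\leq N_{0}$.

We now have $V=W\oplus C_{V}(H)$ with $W\cong U$. If there is a form, then $C_{V}(H)=W^{\perp}$, so $W$ is non-degenerate, and its form is proportional to the one defining $C_{0}$. When $\tilde{V}\neq V$, the decomposition lifts to $\tilde{V}$ by the same vanishing of cohomology. Thus $H$ is natural.
\end{proof}

\section{Proof of Theorem \ref{main}}

It remains to pass from a natural subgroup to a normal subset.

\begin{lemma}\label{finish}
Let $G=\langle A\rangle$ be a classical group as above. If a natural subgroup $H$ consists of short elements, then so does some non-central conjugacy class of $G$.
\end{lemma}

\begin{proof}
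Suppose first that there is a form. Let $W=[\tilde{V},H]$, let $z\in W$ be a non-zero singular vector, and let $E(z)$ be the unipotent radical of the stabilizer of $\langle z\rangle$ in $G$. There is a $G_{z}$-equivariant epimorphism $E(z)\to z^{\perp}/\langle z\rangle$. Its kernel is trivial or consists of the transvections with centre $\langle z\rangle$, and lies in $H$. The image of $H\cap E(z)$ is $(W\cap z^{\perp})/\langle z\rangle$.

Let $T$ be the set of conjugates of a long root element of $H$ by the elements of $B(\Lambda)$; it generates $G$. Let $J$ be generated by those elements $h^{-1}th$, with $h\in H$ and $t\in T$, which fix $z$. Let $M\leq z^{\perp}$ be the smallest $J$-invariant subspace containing $W\cap z^{\perp}$. It is the sum of at most $n$ translates of $W\cap z^{\perp}$ by short elements of $J$. So every element of $E(z)$ with image in $M/\langle z\rangle$ is short.

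The space $X=M+W$ is $H$-invariant, and $M=X\cap z^{\perp}$. Let $t\in T$. Since $t$ has support at most $2$, it fixes two linearly independent singular vectors of $W$, which we may write as $h_{1}z$ and $h_{2}z$ with $h_{i}\in H$. Then $t$ preserves the two distinct hyperplanes $h_{i}M=X\cap(h_{i}z)^{\perp}$ of $X$, and so it preserves $X$. A proper $G$-submodule of $\tilde{V}$ has dimension at most $1$. Hence $X=\tilde{V}$, $M=z^{\perp}$, and all of $E(z)$ is short.

The group $E(z)$ is transitive on the singular points not perpendicular to $z$. Any singular point can be made non-perpendicular to $z$ by an element of $B(n)$, then moved into $W$ by $E(z)$, and then moved to $\langle z\rangle$ by $H$. So every conjugate of $E(z)$ consists of short elements.

Now let $G=\SL(V)$. In the first two paragraphs, take for $z$ a non-zero linear form vanishing on $C_{V}(H)$, for $z^{\perp}$ its kernel, and for $E(z)\cong\ker z$ the group of transvections with this axis. The same argument shows that $E(z)$ is short. By duality, so is the group of transvections with centre a given point of $W$. Since $E(z)$ is transitive on the points outside $\ker z$, any point can be moved to the given one by a short element, as before. So all transvections are short.
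\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\delta<1$. By enlarging $C$ we may disregard finitely many groups. For groups of Lie type of rank bounded in terms of $\delta$, the result is contained in \cite{BGT,PS}. Thus $G$ is an alternating group of large degree $n$, or a classical group of large dimension $n$.

In the first case $|A|\geq n^{\delta n/2}$. By Proposition~\ref{alt} there is an element $x\neq1$ of length $n^{O_{\delta}(1)}$ moving at most $n/2$ points. The main theorem of \cite{BGHHSS} states that a generating set containing a non-trivial element which moves at most $0.63n$ points has diameter $n^{O(1)}$. Applying it to $A\cup\{x\}$ gives $\diam(G,A)\leq n^{O_{\delta}(1)}$.

In the second case, the preimage of $A$ in the corresponding group $\SL(V)$, $\SU(V)$, $\Symp(V)$ or $\Omega(V)$ generates that group. Since $|G|\geq q^{n^{2}/3}$, it satisfies (\ref{hyp}) with $\delta/3$ in place of $\delta$, and $\Lambda=O(\log|G|)$. By Proposition~\ref{natural} and Lemma~\ref{finish}, some non-trivial conjugacy class of $G$ consists of elements of length at most $(\log|G|)^{O_{\delta}(1)}$. By the theorem of Liebeck and Shalev \cite{LS}, every element of $G$ is a product of $O(\log|G|)$ members of this class. This completes the proof.
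\end{proof}

\begin{thebibliography}{30}

\bibitem{BBS} L. Babai, R. Beals, \'A. Seress, On the diameter of the symmetric group: polynomial bounds. \emph{Proceedings of the Fifteenth Annual ACM-SIAM Symposium on Discrete Algorithms} (2004), 1108--1112.

\bibitem{BS} L. Babai, \'A. Seress, On the diameter of permutation groups. \emph{European J. Combin.} \textbf{13} (1992), 231--243.

\bibitem{BGHHSS} J. Bamberg, N. Gill, T. P. Hayes, H. A. Helfgott, \'A. Seress, P. Spiga, Bounds on the diameter of Cayley graphs of the symmetric group. \emph{J. Algebraic Combin.} \textbf{40} (2014), 1--22.

\bibitem{BGT} E. Breuillard, B. Green, T. Tao, Approximate subgroups of linear groups. \emph{Geom. Funct. Anal.} \textbf{21} (2011), 774--819.

\bibitem{DMP} D. Dona, A. Mar\'oti, L. Pyber, Growth of products of subsets in finite simple groups. \emph{Bull. Lond. Math. Soc.} \textbf{56} (2024), 2704--2710.

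\bibitem{Eberhard} S. Eberhard, Diameter of classical groups generated by transvections. \emph{J. Algebra} \textbf{653} (2024), 220--256.

\bibitem{EJ} S. Eberhard, U. Jezernik, Babai's conjecture for high-rank classical groups with random generators. \emph{Invent. Math.} \textbf{227} (2022), 149--210.

\bibitem{EMST} S. Eberhard, E. Maini, L. Sabatini, G. Tracey, Diameter bounds for arbitrary finite groups and applications. arXiv:2604.15303.

\bibitem{EMPS} S. Eberhard, B. Murphy, L. Pyber, E. Szab\'o, Growth in linear groups. \emph{Duke Math. J.}; arXiv:2107.06674.

\bibitem{EKL} S. Evra, G. Kindler, N. Lifshitz, Polynomial Bogolyubov for special linear groups via tensor rank. Preprint, 2024.

\bibitem{GHS} M. Garonzi, Z. Halasi, G. Somlai, On the diameter of Cayley graphs of classical groups with generating sets containing a transvection. Preprint, 2022.

\bibitem{GLPS} N. Gill, N. Lifshitz, L. Pyber, E. Szab\'o, Initiating the proof of the Liebeck--Nikolov--Shalev conjecture. arXiv:2408.07800.

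\bibitem{GS} R. M. Guralnick, J. Saxl, Generation of finite almost simple groups by conjugates. \emph{J. Algebra} \textbf{268} (2003), 519--571.

\bibitem{HMPQ} Z. Halasi, A. Mar\'oti, L. Pyber, Y. Qiao, An improved diameter bound for finite simple groups of Lie type. \emph{Bull. Lond. Math. Soc.} \textbf{51} (2019), 645--657.

\bibitem{Helfgott} H. A. Helfgott, Growth and generation in $\SL_{2}(\mathbb{Z}/p\mathbb{Z})$. \emph{Ann. of Math. (2)} \textbf{167} (2008), 601--623.

\bibitem{HS} H. A. Helfgott, \'A. Seress, On the diameter of permutation groups. \emph{Ann. of Math. (2)} \textbf{179} (2014), 611--658.

\bibitem{JP} W. Jones, B. Parshall, On the $1$-cohomology of finite groups of Lie type. \emph{Proceedings of the Conference on Finite Groups (Park City, 1975)}, Academic Press, New York, 1976, 313--328.

\bibitem{KP} D. Kazhdan, A. Polishchuk, Almost invariant subspaces and operators. Preprint, 2021.

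\bibitem{KL} P. Keevash, N. Lifshitz, Sharp hypercontractivity for symmetric groups and its applications. Preprint, 2023.

\bibitem{LNS} M. W. Liebeck, N. Nikolov, A. Shalev, Product decompositions in finite simple groups. \emph{Bull. Lond. Math. Soc.} \textbf{44} (2012), 469--472.

\bibitem{LS} M. W. Liebeck, A. Shalev, Diameters of finite simple groups: sharp bounds and applications. \emph{Ann. of Math. (2)} \textbf{154} (2001), 383--406.

\bibitem{Lifshitz} N. Lifshitz, Completing the proof of the Liebeck--Nikolov--Shalev conjecture. arXiv:2408.10127.

\bibitem{PS} L. Pyber, E. Szab\'o, Growth in finite simple groups of Lie type. \emph{J. Amer. Math. Soc.} \textbf{29} (2016), 95--146.

\end{thebibliography}
\end{document}
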